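\documentclass[11pt]{amsart}

\usepackage{amsfonts, amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\def \Q {\mathbb{Q}}
\def \PP {\mathbb{P}}
\def \O {\mathcal{O}}
\def \F {\mathcal{F}}
\def \A {\mathcal{A}}
\def \E {\mathcal{E}}
\def \p {\mathfrak{p}}
\def \q {\mathfrak{q}}
\def \x {\mathbf{x}}
\def \y {\mathbf{y}}
\def \N {\mathrm{N}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}

\numberwithin{equation}{section}

\title[Distinct Fields in Hilbert's Irreducibility Theorem]{Hilbert's Irreducibility Theorem and the Number of Distinct Fields in Rational Fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the order of magnitude of the number of distinct fields in Hilbert's Irreducibility Theorem, for every cover of the projective line over every number field. This proves a prediction of Bilu and Gillibert in sharp form, and improves a theorem of Kulkarni and Levin on double covers over $\Q$. For covers of degree at least five we obtain an asymptotic formula. We deduce improved counts of quadratic fields with large class groups. The main argument applies the determinant method to tuples of isomorphic fibers with prescribed cross-ratios.
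\end{abstract}

\maketitle

\section{Introduction}

Hilbert's Irreducibility Theorem shows that most fibers of a cover of the line are given by fields, but it does not say how often the same field recurs. This question, studied by Dvornicich and Zannier \cite{DZ}, arises whenever one counts number fields obtained by specialization, as in the constructions of large ideal class groups by Gillibert-Levin \cite{GL}, Bilu-Gillibert \cite{BG}, and Kulkarni-Levin \cite{KL}.

Throughout, $k$ is a number field of degree $\ell$, $C$ is a smooth projective geometrically irreducible curve of genus $g$ over $k$, and $\phi:C\to\PP^1$ is a $k$-morphism of degree $d\geq 2$. We write $H$ for the absolute multiplicative height. Fix a finite set $S$ of places of $k$, a real number $\epsilon>0$, and a thin set $\mho\subset k$. Let $\F(B)$ be the number of $k$-isomorphism classes of fields $k(P)$ of degree $d$ over $k$, where $P\in C(\bar k)$ and
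\begin{align}
\phi(P)&\in k\setminus \mho,\label{cond1}\\
|\phi(P)|_v&<\epsilon \qquad (v\in S),\label{cond2}\\
H(\phi(P))&\le B.\nonumber
\end{align}
Counting subfields of $\bar k$ instead changes this number by a factor of at most $d$. Schanuel's theorem \cite{Sch} gives $\F(B)\ll B^{2\ell}$. The following lower bounds are known.

\begin{theorem}[Bilu-Gillibert {\cite[Th.~3.1]{BG}}, Kulkarni-Levin {\cite[Th.~1.2]{KL}}]
For large $B$ we have $\F(B)\gg B^\ell/\log B$. If $k=\Q$ and $d=2$, then $\F(B)\gg B^2/(\log B)^2$.
\end{theorem}

The first bound comes from fibers above integers, for which see also Bilu and Luca \cite{BL}; the $O(B^\ell)$ integral fibers used there cannot give an exponent above $\ell$. The second rests on a theorem of Stewart and Top \cite[Th.~2]{ST}. Bilu and Gillibert \cite[Rem.~3.2]{BG} predicted that $\F(B)\gg B^{2\ell}/(\log B)^A$ in general, for some $A$. Our main result gives the exact order of $\F(B)$ in every case.

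\begin{theorem}
\label{main}
The following hold for all sufficiently large $B$.
\begin{enumerate}
\item[(a)] If $(g,d)\neq(0,2)$, then
\begin{align*}
\F(B)\asymp B^{2\ell}.
\end{align*}
\item[(b)] If $(g,d)=(0,2)$ and the two branch points of $\phi$ are conjugate over $k$, then
\begin{align*}
\F(B)\asymp \frac{B^{2\ell}}{(\log B)^{1/2}}.
\end{align*}
\item[(c)] If $(g,d)=(0,2)$ and the two branch points are $k$-rational, then
\begin{align*}
\F(B)\asymp \frac{B^{2\ell}}{(\log B)^{\delta}(\log\log B)^{3/2}},\qquad \delta=1-\frac{1+\log\log 2}{\log 2}=0.086\ldots
\end{align*}
\end{enumerate}
\end{theorem}

Thus the prediction holds with $A=1/2$, this value is optimal, and no logarithm is needed unless $\phi$ is a double cover by a conic. For $k=\Q$ and $d=2$, a bound as in (a) was previously accessible through squarefree values of binary forms, which requires either branch points of small degree \cite{Gre,ST} or the $abc$ conjecture \cite{Gra1}. Theorem \ref{main} needs neither.

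We can usually say more. Let $G$ be the geometric monodromy group of $\phi$.

\begin{theorem}
\label{asymp}
Suppose that $(g,d)\neq (0,2)$. Then $\F(B)\sim cB^{2\ell}$ for some $c>0$ in each of the following cases:
\begin{enumerate}
\item[(a)] $|G|\geq 5$; that is, $d\geq 5$ or $\phi$ is not Galois over $\bar k$;
\item[(b)] every branch point has degree at most $2$ over $k$, or $k=\Q$ and every branch point has degree at most $6$;
\item[(c)] the $abc$ conjecture holds for $k$.
\end{enumerate}
\end{theorem}

For covers with $|G|\le 4$ that are not covered by (b), we therefore prove the order of magnitude unconditionally, but the asymptotic formula only under $abc$. Proofs of the $abc$ conjecture have recently been announced (see \cite[\S 1]{KS}). We do not rely on them, and the conjecture is used only in (c). Parts (b) and (c) follow the usual route through squarefree values; compare Poonen \cite{Poo} and Stewart-Xiao \cite{SX}.

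Part (a) comes from an estimate with a power saving. Let $\Gamma$ be the group of $\gamma\in\PGL_2(k)$ such that $\gamma\circ\phi=\phi\circ\sigma$ for some $k$-automorphism $\sigma$ of $C$. Points in the same $\Gamma$-orbit have isomorphic fibers, and other coincidences are rare:

\begin{theorem}
\label{pairs}
Suppose that $|G|\geq 5$, and let $\eta>0$. The number of pairs of non-branch points $x,y\in k$ of height at most $B$, with $y\notin\Gamma x$ and with $\phi^{-1}(x)$ and $\phi^{-1}(y)$ isomorphic over $k$, is
\begin{align*}
O\Big(B^{\ell\left(1+3/\sqrt{2|G|}\right)+\eta}\Big).
\end{align*}
\end{theorem}

Turning to applications, we first count by discriminant.

\begin{corollary}
\label{disc}
Suppose that $(g,d)\neq(0,2)$. The points $P$ satisfying \eqref{cond1} and \eqref{cond2} generate $\gg T^{\frac{1}{g+d-1}}$ extensions of $k$ of degree $d$ whose relative discriminant has norm less than $T$.
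\end{corollary}

For $k=\Q$, $d=2$ and $g\geq 2$, this is a lower bound of the order conjectured by Granville \cite{Gra2} for the number of quadratic twists of a hyperelliptic curve with a nontrivial rational point. It also removes the factor $(\log T)^{-2}$ from \cite[Th.~1.3, Cor.~1.4]{KL}. Write $\rk_m A$ for the largest $s$ such that $(\mathbb{Z}/m\mathbb{Z})^s$ embeds in the abelian group $A$.

\begin{corollary}
\label{class}
Let $m>1$. Let $C/\Q$ be a hyperelliptic curve of genus $g\geq 1$ with a rational Weierstrass point, and put $\rho=\rk_m\Jac(C)(\Q)_{\rm tors}$. Among the quadratic fields $K$ with $|d_K|<T$, there are $\gg T^{\frac1{g+1}}$ imaginary fields with $\rk_m\Cl(K)\geq\rho$, and $\gg T^{\frac1{g+1}}$ real fields with $\rk_m\Cl(K)\geq\rho-1$.

In particular, there are $\gg T^{\frac 1m}$ such imaginary fields with $\rk_m\Cl(K)\geq 2$, and $\gg T^{\frac 1m}$ such real fields with $\rk_m\Cl(K)\geq 1$.
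\end{corollary}

The last bound was already known for even $m$, and stronger bounds are known for some small $m$; see the discussion in \cite[\S 1]{KL}.

The proof of Theorem \ref{main}(a) runs as follows. As in \cite{DZ,ST}, we distinguish fields by their large ramified primes. In Section \ref{primes} we find a positive proportion of fibers ramified at two primes whose product has norm nearly $B^{2\ell}$. If many of these give the same field, then many of the base points are congruent modulo both primes, and so their cross-ratios have very small height. In Section \ref{tuples} we show that few long tuples of isomorphic fibers have given cross-ratios. Theorem \ref{main} is proved in Section \ref{mainproof}. Sections \ref{surfaces} and \ref{asympproof} treat Theorems \ref{asymp} and \ref{pairs}, and the last section contains the applications.

\section{Large primes ramifying in the fibers}
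\label{primes}

We put $X=B^\ell$ and always take $B$ large. Implied constants may depend on the fixed data and on auxiliary parameters such as $\eta$, but not on $B$.

Let $\O$ be the ring of integers of $k$ and $\N$ the absolute norm. For a vector $\x$ with entries in $k$, let $\|\x\|$ be the largest modulus of a conjugate of an entry. A vector $\x=(a,b)\in\O^2$ \emph{represents} $x=a/b$, and $H(x)\leq\|\x\|$. By the finiteness of the class group and the unit theorem, each $x\in k$ has a representative with $\|\x\|\ll H(x)$ whose entries generate an ideal in a fixed finite set. We fix one and call it \emph{standard}. Distinct elements of a nonzero ideal $\mathfrak a$ are at distance at least $\N\mathfrak a^{1/\ell}$, so
\begin{align}
\label{idealcount}
\#\{\alpha\in\mathfrak a: 0<\|\alpha\|\leq B\}\ll X/\N\mathfrak a.
\end{align}
A thin subset of $k$ has $O(X)$ elements of height at most $B$ \cite[\S 9.7]{Serre}.

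Let $\Delta\subset\PP^1(\bar k)$ be the branch locus of $\phi$, let $r=|\Delta|\geq 2$, and let $F$ be a binary form of degree $r$ over $\O$ with zero set $\Delta$. Put $U=\mathbb{A}^1\setminus\Delta$. For $x\in U(k)$, let $K_x$ be the \'etale $k$-algebra of $\phi^{-1}(x)$. Without changing $\F(B)$, we enlarge $\mho$ so that it contains $\Delta\cap k$ and all $x$ for which $K_x$ is not a field. Then $\F(B)$ is the number of isomorphism classes of $K_x$ for $x$ in
\begin{align*}
\A(B)=\{x\in k\setminus\mho : H(x)\leq B,\ |x|_v<\epsilon \text{ for all } v\in S\}.
\end{align*}

We use the standard link between geometric and arithmetic ramification (see \cite[Prop.~4.2]{Bec} and \cite[Th.~7.8]{Bilu}).

\begin{lemma}
\label{ram}
The following holds for all primes $\p$ outside a fixed finite set, whenever $\x\in\O^2$ represents $x\in U(k)$. If $\p$ ramifies in $K_x$, then $\p\mid F(\x)$. If $\ord_\p F(\x)=1$, then $\p$ ramifies in $K_x$.
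\end{lemma}

The next lemma develops the lattice construction of Stewart and Top \cite{ST}.

\begin{lemma}
\label{twoprimes}
Fix $0<\eta<1/10$. There are $\gg X^2$ points $x\in\A(B)$ having a representative $\x\in\O^2$ with $\|\x\|\leq B$ such that $\ord_{\p_1}F(\x)=\ord_{\p_2}F(\x)=1$ for two distinct primes $\p_1,\p_2$ of norm at least $X^{1-2\eta}$.
\end{lemma}

\begin{proof}
Let $k'$ be the splitting field of $F$ over $k$, and let $L_1,L_2$ be nonproportional linear factors of $F$, scaled to have coefficients in $\O_{k'}$. Consider the primes $\p$ of $k$ that split completely in $k'$ and whose norm is a prime number in $[X^{1-2\eta},X^{1-\eta}]$. By Chebotarev's theorem they satisfy $\sum 1/\N\p\gg 1$. Choose a prime $\mathfrak P$ of $k'$ above each. For a pair $\p_1\neq\p_2$ of such primes, let
\begin{align*}
\Lambda=\{\x\in\O^2: L_1(\x)\in\mathfrak P_1,\ L_2(\x)\in\mathfrak P_2\}.
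\end{align*}
This is an $\O$-submodule of index $m=\N(\p_1\p_2)$. Let $\lambda_1\leq\dots\leq\lambda_{2\ell}$ be its successive minima. Multiplying by an integral basis of $\O$ shows that $\lambda_\ell\ll\lambda_1$ and $\lambda_{2\ell}\ll\lambda_{\ell+1}$. Hence $\lambda_1\lambda_{2\ell}\asymp m^{1/\ell}$ by Minkowski's second theorem. Call the pair \emph{good} if $\lambda_{2\ell}\leq B^{1-\eta/2}$.

If the pair is not good, then $\Lambda$ contains a vector $\x\neq 0$ with $\|\x\|\ll m^{1/\ell}B^{-1+\eta/2}$. Were $L_1(\x)=0$, both $L_1(\x)$ and $L_2(\x)$ would lie in $\mathfrak P_2$. This would give $\x\in\p_2\O^2$ and $\|\x\|\geq \N\p_2^{1/\ell}\geq m^{1/\ell}B^{-1+\eta}$, a contradiction. So $L_1(\x)\neq0$, and likewise $L_2(\x)\neq0$. These numbers have norm $X^{O(1)}$, so $\x$ arises from only $O(1)$ pairs. For $M\le X^{2-2\eta}$, the number of pairs with $M<m\leq 2M$ that are not good is therefore $\ll M^2X^{-2+\eta}\leq MX^{-\eta}$. It follows that
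\begin{align}
\label{goodsum}
\sum_{(\p_1,\p_2)\text{ good}}\frac{1}{\N(\p_1\p_2)}\gg 1.
\end{align}

Choose a small ball $\Omega\subset(k\otimes\mathbb{R})^2$ centered at $(0,1/2)$ and a sufficiently divisible integer $M_0$. Call $(a,b)\in\O^2$ \emph{admissible} if it lies in $B\Omega$ and is congruent to $(0,1)$ modulo $M_0$. Admissible vectors satisfy $\|(a,b)\|\leq B$, $|a/b|_v<\epsilon$ for $v\in S$, and all conjugates of $b$ have modulus $\asymp B$.

For a good pair, $\Lambda$ has index prime to $M_0$ and a $\mathbb{Z}$-basis of vectors of size $O(B^{1-\eta/2})$. So it contains $\gg X^2/m$ admissible vectors, and $O(X^2/m)$ vectors of size $O(B)$. A vector $\x\in\Lambda$ has $\ord_{\p_i}F(\x)=1$ unless $L_i(\x)\in\mathfrak P_i^2$ or $\x\in\p_i\O^2$. Each of these conditions defines a subgroup of $\Lambda$ of prime index $\N\p_i$, which omits some basis vector $\mathbf e$. Its translates by $j\mathbf e$, $0\leq j\le B^{\eta/2}$, are disjoint, so it contains only $O(B^{-\eta/2}X^2/m)$ admissible vectors. Thus $\Lambda$ contains $\gg X^2/m$ admissible vectors with $\ord_{\p_1}F(\x)=\ord_{\p_2}F(\x)=1$. Each vector arises from $O(1)$ pairs, so \eqref{goodsum} gives $\gg X^2$ vectors in all.

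By \eqref{idealcount}, only $O(X^2/T)$ of these have entries generating an ideal of norm greater than $T$. Discard them, with $T$ a large constant. For the remaining vectors, $x=a/b$ determines the ideal $(b)$ up to $O(1)$ choices, and hence determines $b$ up to $O(1)$ choices, since its conjugates have modulus $\asymp B$. This gives $\gg X^2$ points $x$, of which only $O(X)$ lie in $\mho$.
\end{proof}

\section{Isomorphic fibers with prescribed cross-ratios}
\label{tuples}

Let $I\to U\times U$ be the finite \'etale cover of degree $d!$ whose geometric fiber above $(x,y)$ is the set of bijections $\phi^{-1}(x)\to\phi^{-1}(y)$. It is a version of the self-twisted cover of D\`ebes \cite{Deb}. A point $(x,y)\in U(k)^2$ lifts to $I(k)$ if and only if $K_x\cong K_y$.

Write $I$ as a closed subvariety of $U\times U\times\mathbb{A}^s$, with coordinates $x,y,z_1,\dots,z_s$. Multiplying each $z_j$ by a constant and a power of $F(x,1)F(y,1)$, we may assume that it is integral over $\O[x,y]$. Homogenizing the integral equations gives an integer $e\geq1$ with the following property. If $Q\in I(k)$ lies above $(a/b,a'/b')$, where $a,b,a',b'\in\O$ have size at most $B$, then
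\begin{align}
\label{zsize}
(bb')^ez_j(Q)\in\O,\qquad \|(bb')^ez_j(Q)\|\ll B^{2e}.
\end{align}

We need Broberg's extension of a theorem of Heath-Brown \cite{HB}, in the form given in \cite[\S 2]{ELV}.

\begin{theorem}[Broberg \cite{Bro}]
\label{broberg}
Let $Z\subset\PP^M$ be a geometrically irreducible variety over $k$ of dimension $m\geq 1$, and let $\eta>0$. The points of $Z(k)$ of height at most $T$ lie on
\begin{align*}
O\big(T^{\ell(m+1)(\deg Z)^{-1/m}+\eta}\big)
\end{align*}
hypersurfaces of degree $O(1)$, none containing $Z$. The constants depend only on $k$, $M$, $\deg Z$, and $\eta$.
\end{theorem}

The following is our main tool. The idea of iterating Theorem \ref{broberg} on a cover whose subvarieties have large degree is taken from Ellenberg, Lawrence, and Venkatesh \cite{ELV}.

\begin{theorem}
\label{key}
Suppose that $r\geq3$. There is an integer $n\geq 3$, depending only on $\phi$, with the following property. Let $\alpha_i,\beta_i\in k$ for $0\le i\le n$. Consider the tuples $(x_0,\dots,x_n)$ of distinct points of $U(k)$ with $K_{x_0}\cong\dots\cong K_{x_n}$ that have representatives $\x_i\in\O^2$ satisfying
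\begin{align*}
\|\x_i\|\leq B,\qquad \x_i=\alpha_i\x_0+\beta_i\x_1\qquad(0\le i\le n).
\end{align*}
The number of these tuples is $O(X)$, uniformly in the $\alpha_i$ and $\beta_i$.
\end{theorem}

\begin{proof}
Put $D=(50e)^4$ and $n=2D^2+(r+4)D+1$. We may assume that there is at least one tuple. Then $(\alpha_0,\beta_0)=(1,0)$, $(\alpha_1,\beta_1)=(0,1)$, and the points $u_i=(\alpha_i:\beta_i)$ are distinct. For $\gamma\in\GL_2$ with columns $\x_0,\x_1$, write $(a_i,b_i)=\alpha_i\x_0+\beta_i\x_1$ and $x_i=a_i/b_i=\gamma(u_i)$.

Let $V$ be the variety of tuples $(\gamma,Q_1,\dots,Q_n)$ in which every $x_i$ lies in $U$ and $Q_i\in I$ lies above $(x_0,x_i)$. It has dimension $4$. Embed it in an affine space $\mathbb{A}^M\subset\PP^M$ by the coordinates $a_i$, $b_i$, and $(b_0b_i)^ez_j(Q_i)$. It is open in a set defined by equations of bounded degree. By B\'ezout's theorem, its closure $\overline V$ has $O(1)$ geometric components, each of degree $O(1)$, uniformly in the $\alpha_i,\beta_i$.

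By \eqref{zsize}, each tuple to be counted lifts to a point of $V(k)$ with integral coordinates, of height $O(B^{2e})$. Note that this exponent does not depend on $n$. Let $\mathcal Q$ be the set of these lifts, and let $\pi:V\to\PGL_2$ be the projection. It suffices to show that $|\pi(\mathcal Q)|\ll X$. We use the following lemma.

\begin{lemma}
\label{degree}
Let $Z\subset\overline V_{\bar k}$ be an irreducible closed subvariety meeting $V$, such that $\pi$ is nonconstant on $Z\cap V$. Then $\deg Z>D$.
\end{lemma}

\begin{proof}
Suppose that $\deg Z\leq D$. Choose a smooth point of $Z\cap V$ and a tangent vector there that is not killed by $d\pi$. Cutting by general hyperplanes through this point and direction, we may assume that $Z$ is a curve. Its smooth projective model $\widetilde Z$ has genus at most $D^2$. The entries of $\gamma$ are among the coordinates, so they define a morphism $\widetilde Z\to\PP^3$ of degree at most $D$. Hence $\det\gamma$ vanishes at no more than $2D$ points, and the maps $x_i=\gamma(u_i)$ and $\gamma^{-1}(\theta)$, for $\theta\in\Delta$, from $\widetilde Z$ to $\PP^1$ have degree at most $D$.

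An element of $\PGL_2$ is determined by its values at three points. Since $r\geq 3$, we can choose $\theta\in\Delta$ such that $f=\gamma^{-1}(\theta)$ is nonconstant. Let $W\subset\widetilde Z$ consist of the zeros of $\det\gamma$, the ramification points of $f$, and the set $x_0^{-1}(\Delta)$, which is empty if $x_0$ is constant. By the Riemann-Hurwitz formula,
\begin{align*}
|W|\leq 2D+(2D^2+2D)+rD<n.
\end{align*}
So $u_i\notin f(W)$ for some $i\geq1$. Take $\zeta\in f^{-1}(u_i)$. Near $\zeta$, we can represent $\gamma$ by a matrix that is invertible over the local ring, and this matrix carries the pair $(u_i,f)$ to $(x_i,\theta)$. As $f$ takes the value $u_i$ at $\zeta$ with multiplicity one, $x_i$ takes the value $\theta$ at $\zeta$ with multiplicity one.

It follows that the normalized pullback of $\phi$ by $x_i$ is ramified above $\zeta$. The pullback by $x_0$ is unramified above $\zeta$, because $x_0(\zeta)\notin\Delta$. But $Q_i$ gives an isomorphism between these two covers over the generic point of $\widetilde Z$, a contradiction.
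\end{proof}

We now prove by induction on $m$ that $|\pi(\mathcal Q\cap Z)|\ll X^{m/4}$ for every irreducible closed $Z\subset\overline V_{\bar k}$ of dimension $m$, with a constant depending on $Z$ only through its degree. This is clear if $Z$ misses $V$ or if $\pi$ is constant on $Z\cap V$, and in particular if $m=0$. If $Z$ is not defined over $k$, its $k$-points lie in its intersection with a distinct conjugate. That intersection has $O(1)$ components of bounded degree and smaller dimension, and the inductive hypothesis applies.

In the remaining case $\deg Z>D$ by Lemma \ref{degree}, so
\begin{align*}
2e(m+1)(\deg Z)^{-1/m}\leq 10eD^{-1/4}=1/5.
\end{align*}
By Theorem \ref{broberg} and B\'ezout's theorem, $\mathcal Q\cap Z$ lies on $O(X^{1/4})$ irreducible subvarieties of $Z$ of bounded degree and dimension $m-1$. This completes the induction. Applying the result to the components of $\overline V$ proves the theorem.
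\end{proof}

\section{Proof of Theorem \ref{main}}
\label{mainproof}

\begin{proof}[Proof of Theorem \ref{main}(a)]
Only the lower bound needs proof. If $r=2$, it is contained in Theorem \ref{asymp}(b), whose proof does not use this section. Suppose that $r\geq3$. Take $n$ from Theorem \ref{key} and put $\eta=1/(32n)$. Let $\mathcal B$ be the set of points given by Lemma \ref{twoprimes}, and for each $x\in\mathcal B$ fix $\x,\p_1,\p_2$ as in that lemma. Note that $\x$ is nonzero modulo $\p_1$ and $\p_2$.

Define the \emph{type} of $x$ to consist of the isomorphism class of $K_x$, the primes $\p_1,\p_2$, and the images of $x$ in $\PP^1(\O/\p_1)$ and $\PP^1(\O/\p_2)$. Each isomorphism class occurs in $O(1)$ types. Indeed, fix $x'\in\mathcal B$ in that class. By Lemma \ref{ram}, the primes $\p_i$ ramify in $K_{x'}$, so they divide $F(\x')$, which is nonzero of norm $O(X^r)$. This leaves $O(1)$ choices for each $\p_i$, and the image of $x$ modulo $\p_i$ is one of at most $r$ zeros of $F$.

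Split the points of each type into disjoint tuples $(x_0,\dots,x_n)$, with at most $n$ points left over. In each tuple write $\x_i=\alpha_i\x_0+\beta_i\x_1$, so that
\begin{align*}
\alpha_i=\frac{\det(\x_i,\x_1)}{\det(\x_0,\x_1)},\qquad \beta_i=\frac{\det(\x_0,\x_i)}{\det(\x_0,\x_1)}.
\end{align*}
All these determinants lie in $\p_1\p_2$ and have size at most $2B^2$. Therefore
\begin{align*}
H(\alpha_i),H(\beta_i)\leq 2B^2\,\N(\p_1\p_2)^{-1/\ell}\leq 2B^{4\eta}.
\end{align*}
As $(\alpha_i,\beta_i)$ is fixed for $i=0,1$, there are $O(X^{16n\eta})=O(X^{1/2})$ possible systems of coefficients. By Theorem \ref{key}, the total number of tuples is $O(X^{3/2})$. The number of points left over is $O(\F(B))$. Hence
\begin{align*}
X^2\ll|\mathcal B|\ll X^{3/2}+\F(B),
\end{align*}
and so $\F(B)\gg X^2$.
\end{proof}

For part (c) we transfer Ford's solution of the multiplication table problem to ideals. Put $\mathcal L(X)=(\log X)^{-\delta}(\log\log X)^{-3/2}$.

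\begin{lemma}
\label{table}
Let $\Sigma$ be a finite set of places of $k$. The number of squarefree ideals prime to $\Sigma$ of the form $\mathfrak a\mathfrak b$, with $\N\mathfrak a,\N\mathfrak b\leq X$, is $\asymp X^2\mathcal L(X)$.
\end{lemma}

\begin{proof}
Let $A(X_1,X_2)$ be the number of distinct products of positive integers $a\leq X_1$ and $b\leq X_2$. Ford's theorem \cite{Ford} gives $A(X_1,X_2)\asymp X_1X_2\mathcal L(X_1)$ for $3\leq X_1\leq X_2$ (see \cite[\S 1]{Kou} for this form). Using the trivial bound when $e_1e_2>X^{1/2}$, we obtain
\begin{align}
\label{ford}
A(X/e_1,X/e_2)\ll X^2\mathcal L(X)\frac{\log(2e_1e_2)}{e_1e_2}\qquad(e_1,e_2\geq1).
\end{align}

Let $y_j=\exp(j^{1/4})$. By the prime ideal theorem with the classical error term, any fixed number field has $(1+O(j^{-3/4}))\,y_j/(4j)$ primes with norm in $(y_j,y_{j+1}]$. The same formula holds for $(y_{j-1},y_j]$. Given two number fields, match primes of the first in the former interval with primes of the second in the latter. We obtain an injection $\iota$ with $\N\iota(\p)\leq\N\p$, defined on the primes of the first field outside a set $\E$ that satisfies
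\begin{align*}
\sum_{\p\in\E}\frac{\log\N\p}{\N\p}\ll\sum_j j^{-3/2}<\infty.
\end{align*}
We may arrange that its image avoids any given finite set. Extend $\iota$ multiplicatively.

For the upper bound, take $\iota$ from $k$ to $\Q$. Let $\mathfrak e_1,\mathfrak e_2$ be the parts of $\mathfrak a,\mathfrak b$ supported on $\E$. For given $\mathfrak e_1,\mathfrak e_2$, there are at most $A(X/\N\mathfrak e_1,X/\N\mathfrak e_2)$ products. By \eqref{ford}, the sum over $\mathfrak e_1,\mathfrak e_2$ is $O(X^2\mathcal L(X))$.

For the lower bound, take $\iota$ from $\Q$ to $k$, avoiding $\Sigma$. For $a,b\leq X$, write $a=e_1a'$ and $b=e_2b'$, where $a'b'$ is the product of the primes outside $\E$ that divide $ab$ exactly once. Every prime dividing $e_1e_2$ exactly once lies in $\E$, so the sum of $\log(2e_1e_2)/(e_1e_2)$ over all possible pairs converges. By \eqref{ford}, there is a constant $e_0$ such that at least half of the distinct products $ab$ have $e_1e_2\leq e_0$. These give $\gg X^2\mathcal L(X)$ distinct squarefree integers $a'b'$. The ideals $\iota(a')\iota(b')$ are as required.
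\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b) and (c)]
Here $r=2$, and we scale $F$ so that $K_x$ is obtained by adjoining a square root of $F(\x)$. Identify $k^2$ with a quadratic \'etale $k$-algebra $E$ in such a way that $F=c_0N_{E/k}$, with $c_0\in k^*$. Then $E$ is a field in case (b), and $E=k\times k$ in case (c). This identifies $\PP^1\setminus\Delta$ with a torus $\mathbb T$ such that $\mathbb T(k)=E^*/k^*$. A translation by an element of $\mathbb T(k)$ changes heights by a bounded factor and multiplies the square class of $F(\x)$ by a constant.

Fix integral representatives for the ideal classes of $\O_E$. Let $\Sigma\supset S$ be a finite set of places containing the archimedean places, the primes below these representatives, the primes ramified in $E$, and those at which $c_0$ is not a unit. Let $\mathfrak t(x)$ be the product of the primes outside $\Sigma$ at which $F(\x)$ has odd order. It depends only on the square class of $F(\x)$, and determines that class up to $O(1)$ choices.

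Let $\mathcal T(X)$ be the set of squarefree ideals prime to $\Sigma$ of the form $N_{E/k}\mathfrak A$, with $\mathfrak A\subset\O_E$. Here we require $\N\mathfrak A\leq X^2$ in case (b), and that both components of $\mathfrak A$ have norm at most $X$ in case (c). We claim that, for suitable constants $c_1,c_2>0$,
\begin{align}
\label{sandwich}
\F(B)\ll|\mathcal T(c_1X)|,\qquad |\mathcal T(c_2X)|\ll\F(B)+X.
\end{align}
Each $x\in\A(B)$ is represented by some $\xi\in\O_E$ of size $O(B)$, and $\mathfrak t(x)$ is the relative norm of a divisor of $(\xi)$. This proves the first inequality.

For the second, take an ideal $\mathfrak A$ for each element of $\mathcal T(c_2X)$, and multiply it by a class representative to make it principal. In case (c), also multiply each component by the square of a rational integer prime to $\Sigma$, so that both have norm $\asymp c_2X$. Choose a generator $\xi$ whose archimedean absolute values all have the same order of magnitude. The corresponding point $x\in\mathbb T(k)$ satisfies $\mathfrak t(x)=N_{E/k}\mathfrak A$ and $H(x)\ll c_2^{1/\ell}B$. It lies in a compact subset of $\prod_{v\in\Sigma}\mathbb T(k_v)$ that is independent of $B$ and $c_2$.

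By weak approximation on $\PP^1$, this compact set is covered by finitely many $\mathbb T(k)$-translates of the nonempty open set on which $|x|_v<\epsilon$ for $v\in S$. So one of finitely many translations moves $\gg|\mathcal T(c_2X)|$ of our points into that open set. Their images have distinct square classes, and have height at most $B$ if $c_2$ is small. Only $O(X)$ of them lie in $\mho\cup\{\infty\}$. This proves \eqref{sandwich}.

Part (c) now follows from Lemma \ref{table}. In case (b), $\mathcal T(X)$ consists of the squarefree ideals of norm at most $X^2$ composed of primes outside $\Sigma$ that split in $E$. The associated Dirichlet series is $\zeta_E(s)^{1/2}$ times a function that is holomorphic and nonzero for $\Re s>1/2$. Delange's Tauberian theorem \cite{Del} gives $|\mathcal T(X)|\asymp X^2/(\log X)^{1/2}$.
\end{proof}

\section{Rational points on covers of $U\times U$}
\label{surfaces}

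The theorem in this section is a variant, over number fields, of Salberger's estimates for surfaces \cite{Sal}. The device of changing the modulus one prime at a time is his. We give a full proof of the form we need.

Let $\nu_m(R)$ be the least possible sum of the degrees of $R$ distinct monomials in $m$ variables. Thus $\nu_1(R)=R(R-1)/2$ and $\nu_2(R)\sim\frac{2\sqrt2}{3}R^{3/2}$. We recall the basic step of the $p$-adic determinant method \cite{HB}.

\begin{lemma}
\label{det}
Let $(f_{ij})$ be an $R\times R$ matrix over $k$ with $f_{1j}=1$, whose columns have projective height at most $T$. Let $\q$ be a squarefree ideal. Suppose that for each $\p\mid\q$ there are power series $\Phi_i$ in $m$ variables over the completion $\O_\p$, and points $\mathbf t_j\in(\p\O_\p)^m$, such that $f_{ij}=\Phi_i(\mathbf t_j)$. If $\N\q^{\nu_m(R)}>(R!\,T^R)^\ell$, then $\det(f_{ij})=0$.
\end{lemma}

\begin{proof}
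Expand each row in monomials. Terms in which two rows use the same monomial vanish, so the determinant has order at least $\nu_m(R)$ at each $\p\mid\q$. If it is nonzero, the product formula gives $\N\q^{\nu_m(R)}\leq(R!\,T^R)^\ell$.
\end{proof}

Let $Y\to U\times U$ be a finite \'etale cover over $k$, with $Y$ geometrically irreducible. Call a geometrically irreducible curve $Z\subset Y$, defined over $k$, \emph{linear} if each of the functions $x,y$ is constant or of degree one on $Z$.

\begin{theorem}
\label{surface}
Fix $0<\beta<1$, $\tau>0$, and linearly independent regular functions $f_1=1,f_2,\dots,f_R$ on $Y$, with $R\tau<\beta\nu_2(R)$. Let $\mathcal Q$ be a set of points $Q\in Y(k)$ satisfying
\begin{align*}
H(x(Q)),H(y(Q))\leq B,\qquad H(f_1(Q):\dots:f_R(Q))\ll B^\tau.
\end{align*}
Then, for any $\eta>0$, all but $O(X^{1+\beta+4\eta})$ points of $\mathcal Q$ lie on linear curves.
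\end{theorem}

\begin{proof}
Choose coordinates $x,y,z_1,\dots,z_s$ on $Y$ as we did for $I$. Their values on $\mathcal Q$ have height $B^{O(1)}$. Away from finitely many primes, $Y$ extends to a finite \'etale cover $\mathcal Y$ of the open subscheme $F(x,1)F(y,1)\neq0$ of $\mathbb{A}^2_{\O}$, on which the $z_j$ and $f_i$ are regular. Say that such a prime $\p$ is \emph{good} for $Q$ if $x,y$ are $\p$-integral at $Q$ and $F(x,1)F(y,1)$ is a $\p$-adic unit there. Then $Q$ reduces to one of the $O(\N\p^2)$ points of $\mathcal Y(\O/\p)$. By Hensel's lemma, on each residue class the $f_i$ are power series over $\O_\p$ in two parameters $x-x_0,y-y_0\in\p\O_\p$.

Put $h=\lceil\beta/\eta\rceil$ and $h'=\lceil1/\eta\rceil+1$. Let $\Pi$ be a set of $J$ primes with norms in $[X^\eta,2X^\eta]$, where $J$ is a large constant chosen below. For each $Q$, the number of primes in $\Pi$ that are not good is bounded independently of $J$.

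Let $\q$ be a product of $h$ distinct primes of $\Pi$, so that $\N\q\geq X^\beta$. By Lemma \ref{det}, for each class in $\mathcal Y(\O/\q)$ we can fix a nonzero linear combination of the $f_i$ that vanishes at all points of $\mathcal Q$ in that class. For $Q$ in the class, denote its zero locus by $D_\q(Q)$. Altogether these curves have $O(X^{2h\eta})$ geometric components, each of degree bounded independently of $J$.

Discard $Q$ if it lies on a component of $D_\q(Q)$ and on a different component of $D_{\q'}(Q)$, where $\q,\q'$ are good for $Q$ and differ in at most one prime. These two curves are determined by the class of $Q$ modulo $\operatorname{lcm}(\q,\q')$, so we discard $O(X^{2(h+1)\eta})$ points. Any two good moduli are joined by a chain of such changes. Hence each remaining $Q$ lies on an irreducible curve $Z$ that is a component of $D_\q(Q)$ for \emph{every} good $\q$.

We may also discard $O(1)$ points from each component. In particular we may assume that $Z$ is defined over $k$. Suppose that $Z$ is not linear. Then one of $x,y$, say $x$, has degree at least $2$ on $Z$, so some coordinate $w$ does not lie in $k(x)\subset k(Z)$. Fix these choices for each $Z$. Let $p_Z(x,w)=0$ be the irreducible equation relating them, scaled to have a coefficient equal to $1$. Its degree is bounded.

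If $\mathcal Q\cap Z$ gives more than $(\deg p_Z)^2$ points $(x,w)$, then by B\'ezout's theorem $(\deg p_Z)^2+1$ of them determine $p_Z$ up to a scalar. By Cramer's rule, $p_Z$ then has height $B^{O(1)}$. So after discarding $O(1)$ points from each $Z$, we may assume that $p_Z$ has height $B^{O(1)}$ and that $\partial p_Z/\partial w$ does not vanish at $Q$. For all but a bounded number of $\p\in\Pi$, the prime $\p$ is then good for $Q$, the polynomial $p_Z$ is $\p$-integral, and $(\partial p_Z/\partial w)(Q)$ is a $\p$-adic unit. The bound is independent of $J$, so we can fix $J$ such that $h'$ such primes always exist. Let $\q^*$ be their product, and let $\q$ be the product of $h$ of them.

Attach to $Q$ the following data: the ideals $\q$ and $\q^*$, the class of $Q$ modulo $\q$, the component $Z$ of $D_\q(Q)$, and the residues of $x$ and $w$ modulo $\q^*/\q$. At each prime, $w$ is a simple root of $p_Z(x,\cdot)$. So the number of possible data is
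\begin{align*}
\ll\N\q^2\,\N(\q^*/\q)\ll X^{(h+h')\eta}.
\end{align*}

For points with the same data, $w$ is a power series over $\O_\p$ in one parameter $x-x_0\in\p\O_\p$, at each $\p\mid\q^*$. Apply Lemma \ref{det} to the functions $x^iw^j$ with $0\leq i<t$ and $j\in\{0,1\}$. Here $R=2t$, $\nu_1(R)=t(2t-1)$, $T\ll B^{t+O(1)}$, and $\N\q^*\geq X^{1+\eta}$, so the lemma applies if $t$ is a large constant. These functions are linearly independent on $Z$, and a nonzero combination of them vanishes at all the points in question. Hence only $O(1)$ points share the same data.

The theorem follows, since $(h+h')\eta$ and $2(h+1)\eta$ are both at most $1+\beta+4\eta$.
\end{proof}

\section{Proof of Theorem \ref{asymp} and Theorem \ref{pairs}}
\label{asympproof}

\begin{proof}[Proof of Theorem \ref{pairs}]
Each pair lifts to a $k$-point on a connected component $Y$ of $I$. Being smooth and connected with a rational point, $Y$ is geometrically irreducible. The group $G$ acts freely on the set of bijections from a fixed set to a fiber of $\phi$. So above a line on which $x$ or $y$ is constant, every geometric component of $I$ has degree $|G|$. This shows that $Y$ has degree $n\geq|G|$ over $U\times U$, and that neither $x$ nor $y$ is constant on a linear curve. A linear curve is therefore a rational section of $I$ above the graph of some $\gamma\in\PGL_2(k)$. Such a section is an isomorphism between $\phi$ and its pullback by $\gamma$, so $\gamma\in\Gamma$.

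Let $z$ be a regular function generating $k(Y)$ over $k(x,y)$. Apply Theorem \ref{surface} to the functions $x^iy^jz^h$ with $0\leq i,j<t$ and $0\leq h<n$. We have $R=nt^2$, $\tau=2t+O(1)$, and $\nu_2(R)/R\sim\frac23\sqrt{2n}\,t$. For large $t$, any $\beta$ with $3/\sqrt{2|G|}<\beta<1$ is allowed, and such $\beta$ exist because $|G|\geq5$.
\end{proof}

The asymptotic formula will follow from the next condition.

\medskip
\noindent(R)\quad For every $\eta>0$ there is a finite set $\Phi\subset\PGL_2(\bar k)$ and, for each large $B$, a set $\E$ of at most $\eta X^2$ points, such that $y\in\Phi x$ whenever $x,y\in\A(B)\setminus\E$ and $K_x\cong K_y$.

\begin{lemma}
\label{limit}
If {\rm (R)} holds, then $\F(B)\sim cX^2$ for some $c>0$.
\end{lemma}

\begin{proof}
An element of $\Phi$ that is not defined over $k$ maps at most two rational points to rational points. If $\gamma\in\PGL_2(k)\setminus\Gamma$, then $I$ has no rational section above the graph of $\gamma$, so the $x$ with $K_{\gamma x}\cong K_x$ form a thin set. Adding $O(X)$ points to $\E$, we may assume that $1\in\Phi\subset\Gamma$. Put
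\begin{align*}
\F_\Phi(B)=\sum_{x\in\A(B)}\frac{1}{|\Phi x\cap\A(B)|}.
\end{align*}
The points with a given field contribute at least $1$ to this sum, and those among them outside $\E$ contribute at most $1$. Hence
\begin{align}
\label{approx}
\F(B)\leq\F_\Phi(B)\leq\F(B)+|\E|.
\end{align}

Let $S'\supset S$ be a finite set of places containing the archimedean ones, such that $\Phi\subset\PGL_2(\O_v)$ for $v\notin S'$. For $\gamma\in\Phi$, the ratio $H(\gamma x)/H(x)$ extends to a continuous function on $\prod_{v\in S'}\PP^1(k_v)$. So, outside a thin set of $x$, the summand (extended by zero) is a fixed bounded function of
\begin{align*}
(x,H(x)/B)\in\prod_{v\in S'}\PP^1(k_v)\times[0,1],
\end{align*}
continuous outside a null set. By the theorems of Schanuel \cite{Sch} and Peyre \cite[\S\S5--6]{Pey}, the number of $x$ with $H(x)\leq B$ is asymptotic to a constant times $X^2$, and these pairs become equidistributed for an absolutely continuous measure of full support. Thus $\F_\Phi(B)/X^2$ converges, and $|\A(B)|\gg X^2$.

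Since $\eta$ is arbitrary, \eqref{approx} shows that $\F(B)/X^2$ converges. The limit is positive, because $\F(B)\geq(|\A(B)|-|\E|)/|\Phi|\gg X^2$ for a small fixed $\eta$.
\end{proof}

For the remaining cases we use a condition on the values of $F$ at standard representatives.

\medskip
\noindent(SF)\quad For every $\eta>0$ there is a $T$ such that, for large $B$, at most $\eta X^2$ points $x\in U(k)$ with $H(x)\leq B$ have $\p^2\mid F(\x)$ for some prime with $\N\p>T$.

\begin{lemma}
\label{SF}
Condition {\rm (SF)} holds in cases {\rm (b)} and {\rm (c)} of Theorem \ref{asymp}.
\end{lemma}

\begin{proof}
A large prime divides the value of at most one irreducible factor $F_1$ of $F$, so we treat the factors separately. If $F_1$ is linear, then \eqref{idealcount} shows that $O(X^2/\N\p^2)$ points have $\p^2\mid F_1(\x)$. If $F_1$ is quadratic with linear factor $L$, then $\p^2\mid F_1(\x)$ forces $L(\x)\in\mathfrak P^2$ for a prime $\mathfrak P\mid\p$ of the splitting field. As $L$ is injective on $\O^2$, the same bound follows from \eqref{idealcount} for that field. Summing over $\p$ settles these factors. For $k=\Q$ and $\deg F_1\leq6$, the required estimate is due to Greaves \cite{Gre}.

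Now assume $abc$ for $k$, and let $\deg F_1\geq3$. We adapt an argument of Granville \cite{Gra1}. If $\N\p\leq B^{1/2}$, counting residue classes modulo $\p^2$ again gives $O(X^2/\N\p^2)$ points. Call $x$ \emph{bad} if $H(x)\le B$ and $\p^2\mid F_1(\x)$ for some $\p$ with $\N\p>B^{1/2}$. We must show that there are $o(X^2)$ bad points. By Elkies \cite{Elk}, $abc$ implies that for each squarefree binary form $\Psi$ over $\O$, the radical of a nonzero value $\Psi(\x)$ has norm $\gg H(x)^{\ell(\deg\Psi-3)}$. Hence
\begin{align}
\label{elkies}
\prod_{\p\mid\Psi(\x)}\N\p^{\,\ord_\p\Psi(\x)-1}\ll_\Psi H(x)^{3\ell}.
\end{align}

Fix a positive integer $n$; the constants in the rest of the proof do not depend on it. The sum of $1/\N\p$ over principal primes diverges. So there is a finite set of prime elements, all of whose conjugates have modulus at least $n$, such that all but $O(X^2/n)$ of our vectors $(a,b)$ have $\varpi\mid a$ and $\varpi'\mid b$ for some $\varpi,\varpi'$ in the set. For each such bad $x$, put $\xi=\varpi'/\varpi$. The $n$ points $x'=\xi x+j$, $1\leq j\leq n$, have height $O(B)$.

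The finitely many forms $F_1(a-jb,\xi b)$ are irreducible. At most $r^2$ of them are proportional to a given one, since an affine map is determined by the images of two roots. Let $\Psi$ be the product of a set of representatives, with denominators cleared. If $x'$ arises from $(\xi,j)$, the corresponding factor of $\Psi(\x')$ is divisible by the square of a prime of norm greater than $B^{1/2}$. By \eqref{elkies}, for large $B$ this happens for at most $6\ell$ factors. So each $x'$ arises at most $6\ell r^2$ times, and there are $O(X^2/n)$ bad points. As $n$ is arbitrary, the lemma follows.
\end{proof}

\begin{lemma}
\label{SFR}
If $(g,d)\neq(0,2)$, then {\rm (SF)} implies {\rm (R)}.
\end{lemma}

\begin{proof}
Let $L_1,\dots,L_r$ be the linear factors of $F$ over a finite extension $k'$ of $k$. Given $\eta$, choose $T$ large. After discarding at most $\eta X^2/2$ points, we may assume that the standard representatives satisfy:
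\begin{enumerate}
\item[(i)] $\ord_\p F(\x)\leq1$ if $\N\p>T$;
\item[(ii)] $\ord_\p F(\x)\ll1$ if $\N\p\leq T$;
\item[(iii)] all conjugates of each $L_i(\x)$ have modulus $\asymp B$.
\end{enumerate}
Indeed, (i) is (SF), while (ii) and (iii) only exclude small neighborhoods of the null set $F=0$ at finitely many places. Let $x=a/b$ and $y=a'/b'$ be two remaining points with $K_x\cong K_y$.

Suppose first that $r\geq3$. By Lemma \ref{ram} and (i), $\lambda=F(\x)/F(\y)$ is a unit at all primes of norm greater than $T$. By (ii) and (iii) it has bounded height, so it lies in a fixed finite set. With $w=b'/b$, we obtain a point of the finite \'etale cover
\begin{align*}
Y:\ F(x,1)=\lambda w^rF(y,1)
\end{align*}
of $U\times U$. Since $F(\cdot,1)$ has a simple root, $Y$ and its curves $x=\text{const}$ and $y=\text{const}$ are geometrically irreducible, and these curves are not linear. The map $(x:1:wy:w)$ is birational onto a surface of degree $r$ in $\PP^3$, and sends our point to $(a:b:a':b')$, of height $O(B)$.

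Apply Theorem \ref{surface} to a basis of the polynomials of degree at most $t$ in $x,wy,w$ on $Y$. We have $R\sim rt^2/2$, $\tau=t$, and $\nu_2(R)/R\sim\frac23\sqrt r\,t$. Since $r\geq3$, we may take $\beta=9/10$. So all but $o(X^2)$ of our pairs lie on linear curves, and we add the points occurring in the other pairs to $\E$. A linear curve lies above the graph of some $\gamma$ for which $F(x,1)/F(\gamma x,1)$ is an $r$th power in $\bar k(x)$. Comparing divisors modulo $r$ gives $\gamma\Delta=\Delta$. This leaves finitely many $\gamma$, and (R) follows.

Now suppose that $r=2$. Then $\phi$ is geometrically cyclic and $g=0$, so $d\geq3$. Put $\psi=L_1/L_2$. We may suppose that $k'$ was chosen to contain the $d$th roots of unity and so that $k'(C)=k'(\psi^{1/d})$. By Kummer theory, $\psi(y)\in\psi(x)^j(k'^*)^d$ for some $j$ prime to $d$. At the primes of $k'$ lying above primes of norm greater than $T$, the orders of $\psi(x)$ and $\psi(y)$ lie in $\{0,1,-1\}$, by (i). These three values are distinct modulo $d$. So either all these orders vanish, or $j\equiv\pm1\pmod d$. In both cases one of the numbers $\psi(y)\psi(x)^{\pm1}$ is a unit at all these primes. By (ii) and (iii) it lies in a fixed finite set. As $\psi$ is a linear fractional transformation, (R) follows.
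\end{proof}

\begin{proof}[Proof of Theorem \ref{asymp}]
Cases (b) and (c) follow from Lemmas \ref{SF}, \ref{SFR}, and \ref{limit}. In case (a) we may assume that $r\geq3$, since otherwise (b) applies. Then $\Gamma$ is finite, because it permutes $\Delta$. Theorem \ref{pairs} gives (R) with $\Phi=\Gamma$, and Lemma \ref{limit} applies.
\end{proof}

\section{Proof of Corollary \ref{disc} and Corollary \ref{class}}

\begin{proof}[Proof of Corollary \ref{disc}]
The discriminant of the trace form on $\phi_*\mathcal{O}_C$ is a binary form $\Psi$, of degree $2g+2d-2$ by the Riemann-Hurwitz formula. Away from a fixed finite set of primes, $\phi$ extends to a finite flat cover of $\PP^1$. Its fiber above $x\in U(k)$ is an order in $K_x$ with discriminant $\Psi(\x)$, where $\x$ is standard. At the excluded primes, the exponent in the discriminant $\mathfrak d_{K_x/k}$ is bounded in terms of $k$ and $d$. Hence
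\begin{align*}
\N\mathfrak d_{K_x/k}\ll H(x)^{2\ell(g+d-1)}.
\end{align*}
Now apply Theorem \ref{main}(a), with $B^{2\ell}$ a small constant multiple of $T^{1/(g+d-1)}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{class}]
For each signature, the proof of \cite[Th.~1.3]{KL}, which is based on \cite{GL}, constructs a morphism $\phi:C\to\PP^1$ of degree $2$, a finite set $S$, and a thin set $\mho$ with the following property. Whenever $P$ satisfies \eqref{cond1} and \eqref{cond2} with $\epsilon=1$, the field $\Q(P)$ is quadratic of that signature, and its class group satisfies the stated rank inequality. Since $g\geq1$, Corollary \ref{disc} gives $\gg T^{1/(g+1)}$ such fields.

For the last assertion, use the curve $y^2=(x^m-1)(x^m-4)$. It has genus $m-1$, a rational Weierstrass point, and $\rho\geq2$ by \cite[Lemma~3.3]{GL}.
\end{proof}

\end{document}
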